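# Finitely many waves determine a sound speed or a Riemannian metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** A medium at rest is probed from outside by finitely many point sources or plane waves, and the waves are recorded on its boundary for a finite time. We prove that these formally determined data determine a sound speed, or a Riemannian metric and a density up to diffeomorphism. We assume that the medium has a strictly convex function and that the first arrivals reach each point from sufficiently many directions. There is no smallness assumption, and the competing medium is arbitrary. The proof extends the Rakesh–Salo cancellation of characteristic boundary terms in Carleman estimates.

## 1. Results

Let $n\ge2$. A *medium* is a pair $(g,f)$ of a smooth Riemannian metric and a smooth real function on $\mathbb R^n$, with $g$ Euclidean and $f=0$ outside a compact set. Its wave operator is $\partial_t^2-L$, where
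$$L=\Delta_g-\langle\nabla f,\nabla\,\cdot\,\rangle .$$
A *sound speed* $c$ is the medium $g=c^{-2}dx^2$, $f=(2-n)\log c$, for which $L=c^2\Delta$. We allow two kinds of source.

* A *point source* at $p$ generates the solution of $(\partial_t^2-L)U=\delta_p(x)\delta(t)$ that vanishes for $t<0$. Its *rays* are the unit speed geodesics leaving $p$ at time $0$.
* A *plane wave* with direction $\omega\in S^{n-1}$ generates the solution of $(\partial_t^2-L)U=0$ equal to $\mathbf 1_{t\ge x\cdot\omega}$ for $t\ll0$. Its rays are the geodesics equal to $y+t\omega$, with $y\perp\omega$, for $t\ll0$.

Let $T(x)$ be the first time a ray reaches $x$. A point $x$ other than the source point is *regular* if exactly one ray reaches it at time $T(x)$, and no nontrivial Jacobi field of a variation of this ray through rays vanishes there. For a point source this means that $x$ is not a cut point. The regular set is open, $T$ is smooth on it, and $Z=\nabla T$ is the velocity of the first ray.

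Fix a bounded connected smooth domain $\Omega$ and sources $j=1,\dots,N$, with all point sources outside $\overline\Omega$. We use two hypotheses.

**(C)** There is a smooth function $\psi$ near $\overline\Omega$ with $\nabla^2_g\psi>0$, $\Omega=\{\psi<0\}$ and $\partial\Omega=\{\psi=0\}$.

**(S$_k$)** For each $x\in\overline\Omega$, every nonzero homogeneous polynomial of degree $k$ on $T_x\mathbb R^n$ is positive at $Z_j(x)$ for some source $j$ for which $x$ is regular.

Condition (S$_k$) says that $0$ is interior to the convex hull of these tensors $Z_j(x)^{\otimes k}$, in the space of symmetric $k$-tensors. In particular, (S$_1$) says that the arrival directions do not lie in a closed half-space. Each wave may have caustics in $\Omega$.

Under (C), the supremum $\ell$ of the lengths of geodesic segments in $\overline\Omega$ is finite. Fix
$$t_*>\ell+\max_j\max_{\overline\Omega}T_j .$$
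A second medium $(\tilde g,\tilde f)$ *has the same data* if it equals $(g,f)$ outside $\Omega$ and
$$U_j=\tilde U_j\quad\text{on }\partial\Omega\times(-\infty,t_*),\qquad j=1,\dots,N .$$
Nothing else is assumed about the second medium.

**Theorem 1.** *Let the sound speed $c$ satisfy* (C) *and* (S$_1$). *Every sound speed with the same data equals $c$.*

**Theorem 2.** *Let $(g,f)$ satisfy* (C) *and* (S$_5$). *If $(\tilde g,\tilde f)$ has the same data, there is a diffeomorphism $\Phi$ of $\mathbb R^n$, equal to the identity outside $\Omega$, with $g=\Phi^*\tilde g$ and $f=\tilde f\circ\Phi$.*

Condition (C) holds whenever $\partial\Omega$ is strictly convex and $\overline\Omega$ carries some strictly convex function $\psi_0$. Indeed, take a regularized maximum of $\varepsilon^2\psi_0-\varepsilon$ and a defining function that is strictly convex near $\partial\Omega$. For strictly convex boundary, this covers all nontrapping surfaces and all simply connected domains of nonpositive curvature [PSUZ, Lemmas 2.1, 2.2]. The next result supplies the sources.

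**Proposition 3.**

(a) *Suppose $\overline\Omega$ lies in the interior of a simple domain $\Omega'$ whose geodesics minimize length in $(\mathbb R^n,g)$. Then every sufficiently dense finite set of point sources on $\partial\Omega'$ satisfies* (S$_1$) *and* (S$_5$).

(b) *If every point of $\overline\Omega$ is regular for every plane wave, the same holds for every sufficiently dense finite set of directions.*

(c) *Let $\Omega$ be a ball. There is a set of $n+1$ directions satisfying* (S$_1$), *and a set of $\binom{n+4}{5}+1$ directions satisfying* (S$_5$), *for all $g$ that are Euclidean outside $\Omega$ and $C^2$-close to Euclidean.*

Any simple manifold can be placed as in (a), by extending it slightly and surrounding it with a slow layer. So placed, **every simple surface, and every simple manifold of nonpositive curvature, is determined by finitely many point sources.**

### Previous results

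With infinitely many sources, uniqueness is classical: the full Dirichlet-to-Neumann map determines a metric [BeK]. The single source of [HLO] is a sum over an infinite dense set of points, and the recent paper [ISTU] uses an open set of point sources. The Bukhgeim–Klibanov method [BuK] recovers a speed from one measurement under a convexity condition [SU], but it needs initial data that are nondegenerate throughout the unknown region.

For finitely many impulsive waves entering a medium at rest, recovery of the speed or the metric is a longstanding open problem; see [ORS1, §1]. The best results I know are these.

* One plane wave determines a sound speed close to a constant (Romanov [Ro]; Ma, Potenciano-Machado and Salo [MPS]). There are also results for partially analytic or discretized speeds [Ro, KR].
* One plane wave distinguishes any speed from the constant speed, and $n(n+1)/2$ plane waves distinguish any metric from the Euclidean one (Oksanen, Rakesh and Salo [ORS1]).
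* The preprint [ORS2], which I cite from memory, compares two non-Euclidean media under convexity, no-caustics and spanning conditions. Besides the plane wave data, it requires the boundary values of "complementary solutions", which extend each wave smoothly across its front.
* When the principal part is known, Rakesh and Salo [RS1, RS2] recover a potential from two opposite plane waves. This extends to first order terms [MePS] and to known metrics with a symmetry [MS].

Theorems 1 and 2 compare two media that may both be far from Euclidean, using only the measured waves. To my knowledge, Theorem 2 is new even near the Euclidean metric. We do not settle the problem with a single wave, and in general the number of sources depends on the medium.

### Method

Rakesh and Salo [RS2] compute the boundary term of a Carleman estimate on a wave front. It has no sign, and they cancel it against the term of a reflected wave with the same front. In a general medium no such reflected wave is available.

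We use the fact that this term is *linear in the ray direction $Z$*. After two differentiations along the rays, the trace of the difference of two waves is essentially $\rho(Z,Z)$, where $\rho$ is the difference of the Bakry–Émery Ricci tensors. The boundary term is then an odd polynomial in $Z$, of degree five in general and degree one for sound speeds. Under (S$_k$), a positive combination of these terms vanishes. Tilting the weight by $\sigma^{-1/2}$, where $\sigma$ is the Carleman parameter, absorbs the errors.

We also borrow three other ideas. Comparing waves in their own retarded times goes back to Romanov [Ro]. Coupling curvature to transport equations for a frame follows work on the Einstein equations [A, IK]. The convex layer stripping follows [SU].

## 2. Standard facts about the waves

For a point source, we replace $U$ by its time convolution with $t_+^{(n-3)/2}$. This preserves equality of the data. For both kinds of source the following hold.

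**(W1)** $U=0$ for $t<T(x)$.

**(W2)** Away from the source point, $WF(U)$ consists exactly of the nonzero multiples of $dt-\dot\gamma(t)^\flat$ at the points $(\gamma(t),t)$, where $\gamma$ runs over the rays.

**(W3)** If $x_0$ is regular, then near $(x_0,T(x_0))$ we have $U=u(x,t-T(x))\mathbf 1_{t\ge T(x)}$, where $u(x,s)$ is smooth for $s\ge0$ and $u(x,0)>0$.

Statement (W1) is finite speed of propagation. Statement (W3) is the progressing wave expansion, or Hadamard's expansion [H2, §17.4], whose terms the convolution turns into integer powers of $(t-T)_+$. The expansion is needed only on the set $\{x: T(x)+d(x,x_0)\le T(x_0)+\varepsilon\}$. From the initial time on, this set lies in a thin neighbourhood of the first ray, where $T$ is smooth off the source. Statement (W2) follows from the form of $U$ at early times and propagation of singularities.

By (W2), the traces on $\partial\Omega\times\mathbb R$ exist. By (W1) and (W2),
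$$T(x)=\min\{t:(x,t)\in\operatorname{supp}U\}.\tag{1}$$
Put $H=LT$ and $A=u(\cdot,0)$. Substituting (W3) in the wave equation gives
$$|\nabla T|=1,\qquad Pu:=Lu-2Z\partial_su-H\partial_su=0,\qquad 2ZA+HA=0,\qquad A>0 .\tag{2}$$
Here $L$ and $Z$ act in $x$ at fixed $s$.

We also use Tataru's theorem ([T]; [KKL, Theorem 3.16]) in the following form. It extends to distributions by mollifying in time.

**(UC)** Let $D'\subset D$ be open. If $(\partial_t^2-L)w=0$ on $D\times(-\infty,t_*)$ and $w=0$ over $D'$, then $w=0$ where $t+\operatorname{dist}_D(x,D')<t_*$. The distance is measured along paths in $D$.

## 3. The local theorem

**Proposition 4.** *Let two media be given on a neighbourhood $V$ of $x_0$. For finitely many $j$, let real functions $T_j\in C^\infty(V)$ and $u_j\in C^\infty(V\times[0,s_0])$ satisfy* (2) *for the first medium, and let $\tilde T_j,\tilde u_j$ satisfy it for the second. Let $\psi(x_0)=0$, $d\psi\neq0$ and $\nabla_g^2\psi>0$. Suppose that $g,f,T_j,u_j$ equal $\tilde g,\tilde f,\tilde T_j,\tilde u_j$ where $\psi>0$. Assume one of the following.*

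(i) *Both media are sound speeds, and the vectors $Z_j(x_0)$ satisfy* (S$_1$).

(ii) *The vectors $Z_j(x_0)$ satisfy* (S$_5$), *and there is a vector field $\nu$ with $\nu\psi\ne0$ whose integral curves are unit speed geodesics of both metrics.*

*Then the media agree near $x_0$.*

The proof occupies this section. We write $\delta h=h-\tilde h$. The symbol $O(h_1,h_2,\dots)$ denotes a linear combination of the components of $h_1,h_2,\dots$ with fixed smooth coefficients, which may depend on both media.

Let $k=1$ in case (i) and $k=5$ in case (ii). The map $\mu\mapsto\sum\mu_jZ_j(x_0)^{\otimes k}$ is onto the symmetric tensors, and its kernel contains a vector with positive entries. After shrinking $V$, the tensors $Z_j^{\otimes k}$ therefore span at every point, and there are smooth functions $\mu_j>0$ with
$$\sum_j\mu_jZ_j^{\otimes k}=0\quad\text{on }V.\tag{3}$$

Choose an orthonormal frame $E_1,\dots,E_n$ in each medium. In case (i), take $E_a=c\,\partial_a$. In case (ii), take a common frame on $\{\psi=0\}$ with $E_n=\nu$, and parallel transport it along $\nu$ in each metric. The two frames agree where $\psi>0$. Put
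$$\Gamma_{abc}=\langle\nabla_{E_a}E_b,E_c\rangle,\quad F=\nabla^2f,\quad \mathcal R=\operatorname{Ric}+F,\quad z_a=E_aT,\quad S=\nabla^2T,$$
and let $R$ be the curvature tensor. We often omit the index $j$. Differences of $R,F,\mathcal R,S$ mean differences of their components in the respective frames. The difference $\delta E_a$ is taken in coordinates.

### Step 1. A weight transversal to all the rays

Take a small closed ball $B_0$ centred at $x_0$. Let $K$ be the intersection of $B_0\times[0,s_0]$ with the union of the supports of $\delta E_a,\delta f,\delta T_j,\delta u_j$, all regarded as functions of $(x,s)$. Then $K\subset\{\psi\le0\}$. It suffices to show that $(x_0,0)\notin K$, so suppose that $(x_0,0)\in K$.

Let $\varphi_0=\psi-\varepsilon|x-x_0|^2$ with $\varepsilon>0$ small. There is $\kappa>0$ such that every $\varphi$ that is $C^2$-close to $\varphi_0$ satisfies $\nabla^2\varphi\ge2\kappa g$ and $d\varphi\ne0$ near $B_0$, and also $\nu\varphi\ne0$ in case (ii).

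Let $G=G_j=g-dt^2$, where $t=s+T_j(x)$. Then $\nabla_G^2\varphi-\kappa G\ge\kappa(g+dt^2)$. We can thus fix $\beta>0$ so that, for all such $\varphi$, all $j$ and all small $|m|$, the function $\Psi=\varphi-\beta s^2+ms$ satisfies
$$\nabla_G^2\Psi-\kappa G\ge\tfrac\kappa2(g+dt^2),\qquad q:=G^{-1}(d\Psi,d\Psi)\ge q_0>0\tag{4}$$
on $B_0\times[0,s_0]$.

Let $\mathcal M(\varphi)$ be the set of maximum points of $\varphi-\beta s^2$ on $K$. Since $\mathcal M(\varphi_0)=\{(x_0,0)\}$, this set is close to $(x_0,0)$ when $\varphi$ is close to $\varphi_0$. We claim that an arbitrarily small perturbation achieves $Z_j\varphi\ne0$ on $\mathcal M(\varphi)$ for every $j$.

Fix $j$ and let $\Theta_\tau$ be the flow of $Z_j$. Its orbits are geodesics, so $\tau\mapsto\varphi(\Theta_\tau x)$ is strictly convex for small $|\tau|$. Put
$$b(\tau)=\max_{(x,s)\in K}\big(\varphi(\Theta_\tau x)-\beta s^2\big).$$
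Suppose $Z_j(\varphi\circ\Theta_\tau)(x)=0$ at some $(x,s)\in\mathcal M(\varphi\circ\Theta_\tau)$. Strict convexity then gives
$$b(\tau')\ge\varphi(\Theta_{\tau'}x)-\beta s^2>b(\tau)\qquad\text{for all small }\tau'\ne\tau .$$
This can hold for at most one $\tau$. Replace $\varphi$ by $\varphi\circ\Theta_\tau$ for any other small $\tau$. By compactness, the property obtained persists under small $C^1$ perturbations, so we can treat the indices $j$ in turn. This proves the claim.

Now pick $(x_1,s_1)\in\mathcal M(\varphi)$, and subtract from $\varphi$ a constant and a small positive multiple of $|x-x_1|^2$. We obtain a fixed smooth $\varphi$ and a ball $B\Subset B_0$ centred at $x_1$ such that:

* $\varphi-\beta s^2\le0$ on $K$, with equality at $(x_1,s_1)$;
* equality on $K$ forces $x=x_1$ and $s<s_0/2$;
* $Z_j\varphi\ne0$ on $\overline B$ for all $j$.

### Step 2. Norms and elementary estimates

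Let $M\ge1$ be a constant to be chosen later. For large $\sigma$ put
$$\Psi=\varphi(x)-\beta s^2+M\sigma^{-1/2}s,$$
so that (4) holds. For functions $h(x)$ and $w(x,s)$ define
$$|h|_r=\sum_{|\alpha|\le r}\sigma^{r-|\alpha|}\|e^{\sigma\varphi}\partial_x^\alpha h\|_{L^2(B)},\qquad
\|w\|_r=\sum_{|\alpha|\le r}\sigma^{r-|\alpha|}\|e^{\sigma\Psi}\partial_{x,s}^\alpha w\|_{L^2(B\times(0,s_0))}.$$
We write $X_1\lesssim X_2$ if $X_1\le CX_2+C_Me^{-\eta\sigma}$ for all $\sigma\ge\sigma_0(M)$, with some $\eta>0$. **The constant $C$ is independent of $M$ and $\sigma$.**

We apply estimates only to fixed smooth functions $w$ supported in $K$, and $h$ supported in $\{x:(x,0)\in K\}$. Their norms are at most $e^{o(\sigma)}$. Take a cutoff supported in $B\times[0,s_0)$ and equal to $1$ near $\{x_1\}\times[0,s_0/2]$. By Step 1, it changes these functions only where the weight is exponentially small. Hence estimates for compactly supported functions hold for them in the sense of $\lesssim$.

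We need the following estimates:
$$\sigma|h|_1\lesssim|Zh|_1,\qquad \sigma\|w\|_1\lesssim\|Zw\|_1\qquad(Z=Z_j\text{ or }\nu),\tag{5}$$
$$\|\partial_x^2w\|_0\lesssim\|Lw\|_0+\sigma\|w\|_1,\tag{6}$$
$$|h|_3\lesssim\sigma^{1/2}|Lh|_1,\tag{7}$$
$$|h|_1\lesssim\sigma^{1/2}\sum_{i=0}^n|h_i|_0\qquad\text{if }\Delta_gh=h_0+\sum_{i=1}^n\partial_ih_i.\tag{8}$$

For (5), integrate $Z(e^{2\sigma\varphi}h^2)$ and use $Z\varphi\neq0$ to get $\sigma|h|_0\lesssim|Zh|_0$. Apply this also to first derivatives and absorb the commutators. For $w$, argue at each fixed $s$. Estimate (6) is the elliptic $H^2$ estimate for $e^{\sigma\varphi}w(\cdot,s)$.

For (7) and (8), let $\Lambda=(\sigma^2-\Delta)^{1/2}$. For $v\in C_c^\infty(B)$ and fixed $r$,
$$\|\Lambda^{r+2}v\|_{L^2}\le C\sigma^{1/2}\|\Lambda^re^{\sigma\varphi}\Delta_ge^{-\sigma\varphi}v\|_{L^2}.$$
For $r=0$ this is the elliptic Carleman estimate [H1, §8.3], valid because $\nabla^2\varphi>0$ and $d\varphi\ne0$. For other $r$, apply that case to $\chi\Lambda^rv$, with $\chi=1$ near $\overline B$, as in [KSU]. The commutators, and any first order terms, contribute at most
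$$C\sigma^{1/2}\|\Lambda^{r+1}v\|_{L^2}\le C\sigma^{-1/2}\|\Lambda^{r+2}v\|_{L^2},$$
which is absorbed. The cases $r=1$ and $r=-1$ give (7) and (8).

### Step 3. The Ricci difference controls the geometry

In case (i), put $\theta=\delta\log c$ and
$$Y_0=(\theta,\partial\theta),\qquad\rho=(L\theta)\,\mathrm{Id}.$$
In case (ii), put
$$Y_0=\delta(E_a,\Gamma_{abc},f,E_af),\qquad\rho=\delta\mathcal R .$$
In both cases $\delta(E_a,\Gamma_{abc},f,E_af)=O(Y_0)$. Let $Y_j=\delta(T,z,S,H,A)$ for the $j$th wave, and let $Y$ collect $Y_0$ and all the $Y_j$.

**Lemma 5.** *We have $\delta\mathcal R=\rho+O(Y_0)$ and*
$$|Y|_1+|\delta R|_0\lesssim\sigma^{-1/2}|\rho|_1.\tag{9}$$

*Proof.* We first prove the identity and the bounds
$$|\delta R|_1\lesssim\sigma^{1/2}|\rho|_1,\qquad|Y_0|_1\lesssim\sigma^{-1/2}|\rho|_1.\tag{10}$$

*Case (i).* In Euclidean coordinates, modulo smooth functions of $(c,\partial c)$,
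$$\operatorname{Ric}\equiv(n-2)\,\partial^2\log c+(\Delta\log c)\,\mathrm{Id},\qquad F\equiv(2-n)\,\partial^2\log c .$$
Hence $\delta\mathcal R=\rho+O(Y_0)$. Also $\delta R=O(\theta,\partial\theta,\partial^2\theta)$. By (7), $|\theta|_3\lesssim\sigma^{1/2}|\rho|_1$, and (10) follows.

*Case (ii).* The frame is parallel along $\nu=E_n$. So in each medium
$$[\nu,E_a]=-\Gamma_{anb}E_b,\qquad
\nu\Gamma_{abc}=\langle R(\nu,E_a)E_b,E_c\rangle-\Gamma_{and}\Gamma_{dbc},$$
$$\nu f=E_nf,\qquad\nu(E_af)=F_{na},$$
with repeated frame indices summed. Put $h=(\delta R,\delta F)$. Subtracting gives $\nu Y_0=O(Y_0,h)$, so (5) yields
$$\sigma|Y_0|_1\lesssim|h|_1.\tag{11}$$

Let $*$ denote a linear combination of contractions. The Bianchi and Ricci identities give
$$\nabla_{[i}R_{ab]cd}=0,\qquad \nabla_aR_{abcd}=\pm(\nabla_c\mathcal R_{bd}-\nabla_d\mathcal R_{bc})+R*\nabla f,$$
$$\nabla_aF_{bc}-\nabla_bF_{ac}=R*\nabla f,\qquad
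\operatorname{div}F=2\operatorname{div}\mathcal R-\nabla\operatorname{tr}\mathcal R-\operatorname{Ric}(\nabla f,\cdot).$$
Write these in the two frames and subtract. Using the first frame, regard $\delta R_{abcd}$ as a two-form for each fixed $(c,d)$, and $\delta F_{ac}$ as a one-form for each fixed $c$. The exterior derivatives and divergences of these forms are then $O(h,Y_0,\rho,\partial\rho)$.

The Hodge Laplacian acts on components as $-\Delta_g$ plus terms of order at most one. So each component of $h$ satisfies an equation as in (8), with all $h_i=O(h,Y_0,\rho,\partial\rho)$. Therefore
$$|h|_1\lesssim\sigma^{1/2}\big(|h|_0+|Y_0|_0+|\rho|_1\big).$$
The first two terms are absorbed, using $|h|_0\le\sigma^{-1}|h|_1$ and (11). This proves (10).

*The rays.* In each medium we have $ZT=1$, $\nabla_ZZ=0$, $2ZA=-HA$, and the Riccati and Bochner identities
$$\nabla_ZS=-S^2-R(\cdot,Z)Z,\qquad ZH=-|S|^2-\mathcal R(Z,Z).\tag{12}$$
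Write them in the frames and subtract. Since $Z-\tilde Z=O(Y_0,\delta z)$, we get $Z_jY_j=O(Y_j,Y_0,\delta R,\rho)$. By (5) and (10), $\sigma|Y_j|_1\lesssim\sigma^{1/2}|\rho|_1$. Together with (10), this proves (9). ∎

### Step 4. The Carleman estimate and its boundary term

For a function $v(x)$, define the vector field
$$Q(v)=\big(|\nabla v|^2-\sigma^2|\nabla\varphi|^2v^2\big)\nabla\varphi-2\langle\nabla\varphi,\nabla v\rangle\nabla v .$$
It is a quadratic form in $(\sigma v,\nabla v)$ whose coefficients do not depend on $j$ or $\sigma$. Put also
$$\mathcal N_j(v)=\int_B\big((Z_jv)^2+\sigma^2(Z_j\varphi)^2v^2\big)\,dV_g .$$
The next lemma is the curved form of the computation in [RS2, Appendix A].

**Lemma 6.** *Let $w\in C_c^\infty(B\times[0,s_0))$ be real, and let $v_0=e^{\sigma\varphi}w(\cdot,0)$. For $\sigma\ge\sigma_0(M)$,*
$$c_0\sigma\|w\|_1^2+\sigma\int_B\langle Z_j,Q(v_0)\rangle\,dV_g+2M\sigma^{1/2}\mathcal N_j(v_0)\le C\|P_jw\|_0^2+C|w(\cdot,0)|_1^2,$$
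*where $c_0,C>0$ do not depend on $M$.*

*Proof.* In the coordinates $(x,s)$, the dual metric of $G$ is $|\xi|_g^2-2\tau\,\xi(Z)$, and its volume form is $dV_g\,ds$. Its Laplace–Beltrami operator $\Box$ differs from $P$ by first order terms.

Put $v=e^{\sigma\Psi}w$, $X=\nabla^G\Psi$ and $b=\Box\Psi-2\kappa$. Then
$$e^{\sigma\Psi}\Box w=I_1-\sigma I_2-2\kappa\sigma v,\qquad I_1=\Box v+\sigma^2qv,\quad I_2=2Xv+bv .$$
Consequently
$$-2\sigma I_1I_2\le(I_1-\sigma I_2)^2\le Ce^{2\sigma\Psi}(Pw)^2+C(|\partial v|^2+\sigma^2v^2).\tag{13}$$
Define
$$J=\big(G^{-1}(dv,dv)-\sigma^2qv^2\big)X-(2Xv+bv)\nabla^Gv .$$
The product rule and the identity $Xq=2\nabla_G^2\Psi(X,X)$ give
$$\begin{aligned}-I_1I_2={}&\operatorname{div}_GJ+2(\nabla_G^2\Psi-\kappa G)(\nabla^Gv,\nabla^Gv)\\&+2\sigma^2(\nabla_G^2\Psi+\kappa G)(X,X)\,v^2+v\,G^{-1}(db,dv).\end{aligned}$$
By (4), $(\nabla_G^2\Psi+\kappa G)(X,X)\ge2\kappa q_0$. So for large $\sigma$, the terms after the divergence add up to at least a positive constant times $|\partial v|^2+\sigma^2v^2$.

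The divergence integrates to $-\int_{s=0}ds(J)\,dV_g$. We have $ds(X)=-Z\varphi$ and $ds(\nabla^Gv)=-Zv$. Moreover,
$$G^{-1}(dv,dv)=|\nabla v|^2-2v_sZv,\qquad q=|\nabla\varphi|^2-2\Psi_sZ\varphi,$$
$$Xv=\langle\nabla\varphi,\nabla v\rangle-\Psi_sZv-v_sZ\varphi .$$
The terms containing $v_s$ cancel, which leaves
$$-ds(J)=\langle Z,Q(v)\rangle+2\Psi_s\big((Zv)^2+\sigma^2(Z\varphi)^2v^2\big)-b\,vZv .$$
At $s=0$ we have $\Psi_s=M\sigma^{-1/2}$ and $\sigma\int|b\,vZv|\le C|w(\cdot,0)|_1^2$. Now integrate (13) and absorb its last term. ∎

### Step 5. Differentiating twice along the rays

Fix $j$ and put
$$w_r=Z^ru-\tilde Z^r\tilde u,\qquad r=0,1,2 .$$
We differentiate in each medium before subtracting, because this avoids a loss of derivatives.

**Lemma 7.** *Let $\mathcal E=C_M\sigma^{-1/4}|\rho|_1$, with $C_M$ large enough. Then*
$$\|w_0\|_1+\|Pw_2\|_0\lesssim\|w_2\|_1+\mathcal E,\qquad w_2(\cdot,0)=\tfrac12A\,\rho_{ab}z_az_b+O(Y).$$

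*Proof.* By (2) and (12),
$$Z^2A=\tfrac12A\big(\mathcal R(Z,Z)+|S|^2+\tfrac12H^2\big).$$
This gives the trace formula.

The polarized Bochner formula reads
$$L(Zu)=Z(Lu)+2\langle S,\nabla^2u\rangle+Wu,\qquad W=\nabla H+2\mathcal RZ .$$
Hence $\mathcal C:=[P,Z]=2\langle S,\nabla^2\,\cdot\,\rangle+W+(ZH)\partial_s$, and
$$Pu=0,\qquad PZu=\mathcal Cu,\qquad PZ^2u=2\mathcal CZu+[Z,\mathcal C]u.\tag{14}$$
The last commutator is
$$[Z,\mathcal C]u=2\langle\nabla_ZS,\nabla^2u\rangle+2\langle S,\nabla_Z\nabla^2u-\nabla^2(Zu)\rangle+[Z,W]u+(Z^2H)u_s,$$
where
$$\nabla_Z\nabla^2u-\nabla^2(Zu)=S*\nabla^2u+\nabla S*\nabla u+R*Z*\nabla u,$$
$$[Z,W]=\nabla(ZH)-S\nabla H+2(\nabla_Z\mathcal R)Z-SW .$$

Substitute (12) for $\nabla_ZS$ and $ZH$. Then $\mathcal C$ and $[Z,\mathcal C]$ are combinations of $\partial_s$ and of $\partial_x^\alpha$ with $|\alpha|\le2$. Their coefficients, and those of $P$, are polynomials in:

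* the quantities $E_a,\Gamma,E_af,z,S,H,\mathcal R$ and their first derivatives;
* the components of $R$, *undifferentiated*.

Subtracting the two versions of (14) therefore gives
$$Pw_r=\sum_{l<r}O(w_l,\partial_{x,s}w_l,\partial_x^2w_l)+O(Y,\partial Y,\delta R,\rho,\partial\rho).\tag{15}$$
For $r=0,1$ we also have $Zw_r=w_{r+1}+O(Y)$.

The functions $Y,\delta R,\rho$ do not depend on $s$, and
$$\int_0^\infty e^{2M\sigma^{1/2}s-2\beta\sigma s^2}\,ds\le C_M\sigma^{-1/2}.$$
By (9), the last term of (15) has $\|\cdot\|_0$ norm $\lesssim\mathcal E$, and $\|O(Y)\|_1\lesssim\mathcal E$. For $r=0,1$, estimate (5) now gives
$$\sigma\|w_r\|_1\lesssim\|Zw_r\|_1\lesssim\|w_{r+1}\|_1+\mathcal E .$$
Since $Lw_r=Pw_r+2\partial_sZw_r+H\partial_sw_r$, estimate (6) gives
$$\|\partial_x^2w_r\|_0\lesssim\|Pw_r\|_0+\|w_{r+1}\|_1+\mathcal E .$$
Insert these bounds in (15). We obtain successively $\|Pw_0\|_0\lesssim\mathcal E$, then $\|Pw_1\|_0\lesssim\|w_1\|_1+\mathcal E$, and then $\|Pw_2\|_0\lesssim\|w_2\|_1+\mathcal E$. ∎

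### Step 6. Cancellation

For the $j$th wave, put $w^j=2\sqrt{\mu_j}\,A_j^{-1}w_2$ and $v_j=e^{\sigma\varphi}w^j(\cdot,0)$. Let $\zeta=e^{\sigma\varphi}\rho$. By Lemma 7,
$$\|P_jw^j\|_0\lesssim\|w^j\|_1+\mathcal E,\qquad v_j=\sqrt{\mu_j}\,z_{ja}z_{jb}\zeta_{ab}+e^{\sigma\varphi}O(Y).$$
Define
$$y_j=\sqrt{\mu_j}\,z_{ja}z_{jb}\,(\sigma\zeta_{ab},\nabla\zeta_{ab}),$$
where $\nabla\zeta_{ab}$ is the gradient of the scalar function $\zeta_{ab}$. By (9),
$$\|y_j\|_{L^2}\lesssim|\rho|_1,\qquad\|(\sigma v_j,\nabla v_j)-y_j\|_{L^2}\lesssim|\rho|_0+|Y|_1\lesssim\sigma^{-1/2}|\rho|_1.\tag{16}$$

*The indefinite terms.* Replace $(\sigma v_j,\nabla v_j)$ by $y_j$ in $\langle Z_j,Q(v_j)\rangle$. At each point the result is $\mu_j\Pi(Z_j)$, where $\Pi$ is a homogeneous polynomial that does not depend on $j$. In case (ii) it has degree five. In case (i) we can take it of degree one, because $z_{ja}z_{jb}\zeta_{ab}=\zeta_{11}$, and likewise for the gradients. By (3), $\sum_j\mu_j\Pi(Z_j)=0$. Hence (16) gives
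$$\Big|\sigma\sum_j\int_B\langle Z_j,Q(v_j)\rangle\,dV_g\Big|\lesssim\sigma^{1/2}|\rho|_1^2.\tag{17}$$

*The positive terms.* We claim that
$$|\rho|_1^2\lesssim\sum_j\mathcal N_j(v_j).\tag{18}$$
By (16), and since $\mu_j>0$ and $Z_j\varphi\ne0$, it suffices to show that
$$\int_B\big(|\nabla\zeta|^2+\sigma^2|\zeta|^2\big)\lesssim\sum_j\int_B\Big((z_{ja}z_{jb}z_{jc}E_c\zeta_{ab})^2+\sigma^2(z_{ja}z_{jb}\zeta_{ab})^2\Big).$$
In case (i) this holds pointwise, because the $Z_j$ span.

In case (ii), no nonzero quintic form vanishes on all the $Z_j$. The same is then true of quadratic and cubic forms. So the right side controls the integral of
$$\sigma^2|\zeta|^2+\sum_{a,b,c}(E_a\zeta_{bc}+E_b\zeta_{ca}+E_c\zeta_{ab})^2
=\sigma^2|\zeta|^2+3|\nabla\zeta|^2+6\,E_a\zeta_{bc}\,E_b\zeta_{ac}.$$
As in Korn's inequality, two integrations by parts give, for compactly supported $\zeta$,
$$\int E_a\zeta_{bc}\,E_b\zeta_{ac}\ge\int\sum_c(E_a\zeta_{ac})^2-C\|\zeta\|_{L^2}\|\zeta\|_{H^1}.$$
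The last term is absorbed for large $\sigma$. This proves (18).

*Conclusion.* Apply Lemma 6 to each $w^j$ and sum. Use (17) and (18), together with $|w^j(\cdot,0)|_1\lesssim|\rho|_1$, and absorb the terms $\|w^j\|_1^2$ on the right. We obtain
$$\sigma\sum_j\|w^j\|_1^2+M\sigma^{1/2}|\rho|_1^2\lesssim\sigma^{1/2}|\rho|_1^2+C_M^2\sigma^{-1/2}|\rho|_1^2 .$$
The implied constant does not depend on $M$. Fix $M$ large, and then take $\sigma$ large. The right side is absorbed, so $|\rho|_1$ and all $\|w^j\|_1$ decay exponentially in $\sigma$. By Lemmas 5 and 7, for some $\eta>0$,
$$|Y|_0+\sum_j\|\delta u_j\|_0\le Ce^{-\eta\sigma}.$$

Let $\sigma\to\infty$, noting that $\Psi\ge\varphi-\beta s^2$. Over $B$ we find that $Y=0$ where $\varphi>-\eta$, and $\delta u_j=0$ where $\varphi-\beta s^2>-\eta$. Since $\varphi(x_1)=\beta s_1^2\ge0$, all the functions defining $K$ vanish near $(x_1,s_1)$. This contradicts $(x_1,s_1)\in K$ and proves Proposition 4. ∎

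## 4. Proofs of Theorems 1 and 2

Outside $\overline\Omega$, the difference $U_j-\tilde U_j$ solves the homogeneous wave equation with zero initial and Dirichlet data. Mollifying in time and using the energy identity, we get $U_j=\tilde U_j$ there for $t<t_*$.

The function $\psi$ has exactly one critical point $x_*$ in $\overline\Omega$, namely its minimum [PSUZ, Lemma 2.1]. For $\psi(x_*)\le\lambda\le0$ put
$$D_\lambda=\mathbb R^n\setminus\{x\in\overline\Omega:\psi(x)\le\lambda\}.$$
If $x\in D_\lambda\cap\overline\Omega$, then $\psi$ increases along the geodesic leaving $x$ in the direction $\nabla\psi$. Therefore
$$\operatorname{dist}_{D_\lambda}(x,D_0)\le\ell.\tag{19}$$

Call $\lambda$ *good* if there is a smooth map $\Phi:D_\lambda\to\mathbb R^n$, equal to the identity on $D_0$, with $\Phi^*\tilde g=g$ and $\tilde f\circ\Phi=f$. For Theorem 1 we also require $\Phi=\mathrm{id}$.

The level $0$ is good. By (19), $\Phi$ is unique, because a local isometry of a connected manifold is determined by one germ. Hence there is a least good level $\lambda$. Suppose that $\lambda>\psi(x_*)$.

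**The waves agree on $D_\lambda$.** Put $t_1=t_*-\ell$. We claim that
$$U_j=\Phi^*\tilde U_j\quad\text{on }D_\lambda\times(-\infty,t_1).\tag{20}$$
For a plane wave this follows from (UC) and (19).

For a point source $p$, the difference solves the homogeneous equation away from the discrete set $\Phi^{-1}(p)\setminus\{p\}\subset\overline\Omega$. Removing this set does not change path distances, so (20) holds off it. By (1) and continuity, $\tilde T_j\circ\Phi=T_j>0$ on $D_\lambda\cap\overline\Omega$. The discrete set is therefore empty, which proves (20).

**Common coordinates near $\Sigma=\{\psi=\lambda\}$.** For Theorem 1, keep $\Phi=\mathrm{id}$.

For Theorem 2, use $g$-normal coordinates $(y,r)$ near $\Sigma$, with $r>0$ in $D_\lambda$. For $r>0$, the curve $r\mapsto\Phi(y,r)$ is a unit speed $\tilde g$-geodesic. Continuing these geodesics extends $\Phi$ smoothly across $\Sigma$. By continuity $\Phi^*\tilde g=g$ on $\Sigma$, so $\Phi$ is a local diffeomorphism near $\Sigma$. The integral curves of $\nu=\partial_r$ are unit speed geodesics for both $g$ and $\Phi^*\tilde g$.

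Fix $x_0\in\Sigma$. Use $\Phi$ to identify a small neighbourhood $V$ of $x_0$ with its image, and put $V_+=V\cap D_\lambda$.

**Regularity passes to the second medium.** Suppose $x_0$ is regular for a source in the first medium. By (1) and (20), $\tilde T=T$ on $V_+$. Hence $\tilde T(x_0)=T(x_0)=:t_0$, and in particular $x_0$ is not the source point of the second medium.

Let $\gamma$ be any ray of the second medium with $\gamma(t_0)=x_0$. The metrics agree to infinite order at $x_0$, so $(\psi\circ\gamma)''(t_0)>0$. Thus $\gamma(t)\in V_+$ for all $t$ in some short open interval $I$ with endpoint $t_0$.

For $t\in I$, statements (W2), (W3) and (20) give
$$\dot\gamma(t)=\nabla T(\gamma(t)).$$
Letting $t\to t_0$ determines $\dot\gamma(t_0)$, so $\gamma$ is unique.

For each $t\in I$, the same identity holds for all rays close to $\gamma$. So every Jacobi field $J$ of a variation through rays satisfies $D_tJ=\nabla_J\nabla T$ on $I$, and by continuity at $t_0$. If $J(t_0)=0$, then $D_tJ(t_0)=0$ and $J\equiv0$. Hence $x_0$ is regular in the second medium.

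**Crossing $\Sigma$.** For the sources regular at $x_0$, both waves now have the form (W3). They satisfy $T_j=\tilde T_j$ and $u_j=\tilde u_j$ over $V_+$, for $V$ and $s_0$ small. Proposition 4, applied with $\psi-\lambda$, shows that the media agree near $x_0$. Since $\Sigma$ is compact, some level below $\lambda$ is good. This is a contradiction.

Thus $\lambda=\psi(x_*)$ and $D_\lambda=\mathbb R^n\setminus\{x_*\}$. Theorem 1 follows by continuity.

**The last point.** For Theorem 2, note that $\Phi$ preserves lengths of curves and $n\ge2$, so $\Phi$ has a limit $\tilde x_*$ at $x_*$. It maps radial geodesics to radial geodesics:
$$\Phi(\exp_{x_*}rv)=\widetilde{\exp}_{\tilde x_*}\big(r\,\iota(v)\big),\qquad|v|=1,\quad r>0\text{ small}.$$
Letting $r\to0$ shows that the smooth map $\iota$ is a local isometry of round unit spheres. It is thus a covering between spheres of equal volume, hence an isometry, hence linear. So $\Phi$ extends smoothly to $x_*$.

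Now $\Phi:(\mathbb R^n,g)\to(\mathbb R^n,\tilde g)$ is a local isometry of complete manifolds, and therefore a covering. Since $\mathbb R^n$ is simply connected, $\Phi$ is a diffeomorphism. ∎

## 5. Proof of Proposition 3

A nonzero odd homogeneous polynomial is positive somewhere on the unit sphere. By compactness of the set of normalized polynomials, there is $\varepsilon_n>0$ such that every $\varepsilon_n$-dense set of unit vectors satisfies (S$_1$) and (S$_5$).

(a) The geodesic from $p\in\partial\Omega'$ to $x\in\overline\Omega$ minimizes beyond $x$, so $x$ is regular. The map $(p,x)\mapsto Z_p(x)$ is uniformly continuous. For each $x$ it is onto the unit sphere, as one sees by following geodesics backwards to $\partial\Omega'$. So a sufficiently dense set of sources gives $\varepsilon_n$-dense directions at every $x$.

(b) The map $(\omega,x)\mapsto Z_\omega(x)$ is continuous by regularity. It is injective in $\omega$, because a ray determines its incoming direction. By invariance of domain it is onto the unit sphere for each $x$. Conclude as in (a).

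(c) Let $k\in\{1,5\}$ and $d=\binom{n+k-1}{k}$. Choose unit vectors $\omega_1,\dots,\omega_d$ whose $k$th powers form a basis of the symmetric $k$-tensors. For generic $\omega_0$, all coordinates of $\omega_0^{\otimes k}$ in this basis are nonzero. Since $k$ is odd, we can change the signs of the $\omega_j$ to make them all negative. Then $0$ is interior to the convex hull of $\omega_0^{\otimes k},\dots,\omega_d^{\otimes k}$, and this is an open condition.

If $g$ is $C^2$-close to Euclidean, the ray maps are $C^1$-close to $(y,t)\mapsto y+t\omega_j$ up to any fixed time. All points of $\overline\Omega$ are then regular, with $Z_j$ close to $\omega_j$. ∎
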